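\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bh}{\mathcal{B}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator*{\av}{av}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newcounter{num}[section]
\renewcommand{\thenum}{\thesection.\arabic{num}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{num}\thenum\ }
\newenvironment{stm}[1]{{\sc #1:}\itshape}{\par}
\newenvironment{pf}{\par\smallskip\noindent{\sc Proof:}}{\hfill$\Box$\par}

\begin{document}

\title{The third cohomology group of the CAR algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We show that the bounded Hochschild cohomology group $H^{3}(A,A)$ of the CAR algebra $A$ is nonzero. In fact, the $3$-coboundaries are not norm closed, so the group is infinite-dimensional and not Hausdorff. Hence Sakai's theorem on derivations of simple unital $C^{*}$-algebras does not extend to higher degrees, not even for UHF algebras. This is in contrast with von Neumann algebras, whose cohomology vanishes in every positive degree.
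\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the bounded Hochschild cohomology $H^{n}(A,A)$ of a simple unital $C^{*}$-algebra with coefficients in itself; general references are \cite{J1} and \cite{SS}. The theory grew out of the study of derivations. These are inner on von Neumann algebras, by theorems of Kadison and Sakai. Sakai proved the same for UHF algebras in \cite{S1} and for all simple unital $C^{*}$-algebras in \cite{S2}. So $H^{1}(A,A)=0$ for both classes, and for both one may ask whether the higher groups vanish as well.

For von Neumann algebras this is the Kadison--Ringrose conjecture. It was verified in the type I and hyperfinite cases in \cite{KR1} and \cite{KR2}, for many further algebras by completely bounded methods (cf.\ \cite{CES}, \cite{CPSS}), and in general in the recent preprint \cite{O}.

Much less is known for $C^{*}$-algebras. If $A$ is UHF, averaging over matrix subalgebras shows that every cocycle has a primitive with values in $A^{**}$. The primitive is a weak limit, however, and there is no evident way of keeping its values in $A$. The closest negative results we are aware of concern algebras which are neither simple nor unital: Johnson's perturbation counterexample for $C([0,1])$ tensored with the compact operators (\cite{J3}), and Brown's related examples (\cite{Br}), which include quasi-multipliers that are not sums of left and right multipliers. To our knowledge, the literature contains no separable simple unital $C^{*}$-algebra with $H^{n}(A,A)\neq0$ for some $n \ge 1$.

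We answer the question for simple unital $C^{*}$-algebras in the negative, and the counterexample is the CAR algebra $M_{2^{\infty}}$: its third cohomology group is infinite-dimensional. The obstruction is the unboundedness of triangular truncation (cf.\ \cite{KP}). Its use here is in the spirit of \cite{J3} and \cite{Br}, but we have no centre and no ideals with which to separate the rows of a matrix. Instead we use partial isometries which excise the trace (cf.\ \cite{AAP}). They act as if they had orthogonal ranges on operators which are uniformly smooth in the sense of Galatan and Popa (\cite{GP}). Producing enough smooth operators leads to operator-valued paraproducts, and these carry a logarithmic loss of their own (cf.\ \cite{M}). Our main estimate reduces that loss just enough for the obstruction to survive. Apart from elementary facts and the Golden--Thompson inequality, the proof is self-contained.

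Section 1 fixes notation. The main theorem and its corollaries are in Section 2. In Section 3 we state a lower bound for the norms of primitives and explain how it will be used; the bound is proved in Section 4. Section 5 contains the key estimate (Lemma \ref{row}). In Section 6 we transfer matrices of smooth operators to an irreducible representation of the CAR algebra, and Section 7 finishes the proof.

\section{Bounded cochains on the CAR algebra}

\bn
\begin{stm}{Definition}
For a Banach algebra $A$ and a Banach $A$-bimodule $V$, let $C^{n}(A,V)$ be the space of bounded $n$-linear maps $A^{n}\to V$, and put
\begin{align*}
\delta f(a_{0},\ldots,a_{n})={}&a_{0}f(a_{1},\ldots,a_{n})+\sum_{i=1}^{n}(-1)^{i}f(a_{0},\ldots,a_{i-1}a_{i},\ldots,a_{n})\\
&+(-1)^{n+1}f(a_{0},\ldots,a_{n-1})a_{n}.
\end{align*}
Then $H^{n}(A,V)$ is the kernel of $\delta$ in $C^{n}(A,V)$ modulo $\delta C^{n-1}(A,V)$. We call $f$ a primitive of $\delta f$.
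\end{stm}

\bn
{\sc Notation:} From now on $A=\bigotimes_{n\ge1}M_{2}$, with trace $\tau$ and $\|y\|_{2}=\tau(y^{*}y)^{1/2}$. The tensor factors are called sites. The first $n$ of them generate $A_{n}$, and $A_{\infty}=\bigcup_{n}A_{n}$. A symmetry is a self-adjoint unitary.

We use two representations. First, we regard $A$ as a subalgebra of $\Bh(\Kh)$, where $\Kh=\bigotimes(\C^{2},|0\rangle)$. We write $\Kh=\Kh_{n}\otimes\Kh^{n}$, with $\Kh_{n}$ belonging to the first $n$ sites. For operators on $\Kh$, $b\equiv b'$ means $b-b'\in A$. Second, $\pi$ and $\rho$ denote left and right multiplication on $H=L^{2}(A,\tau)$, and elements of $A$ are also viewed as vectors in $H$.

Let $\Ph_{n}$ be the finite group generated by the Pauli matrices at the first $n$ sites; it spans $A_{n}$. The symbol $\av$ denotes the average over a finite set, and $\lesssim$ denotes an inequality up to an absolute constant.

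\bn\label{averaging}
We recall the usual averaging argument (cf.\ \cite{KR2}, \cite{J1}).

\noindent
\begin{stm}{Proposition}
{\rm (i)} Every cocycle $f\in C^{2}(A,\Bh(\Kh))$ has a primitive $\theta\in C^{1}(A,\Bh(\Kh))$ with $\|\theta\|\le\|f\|$.

{\rm (ii)} If $\theta\in C^{1}(A,\Bh(\Kh))$ and $\delta\theta$ is $A$-valued, then $g_{K}=\av_{U\in\Ph_{K}}U^{*}\theta(U)$ satisfies $\theta(a)\equiv[a,g_{K}]$ for all $a\in A_{K}$.
\end{stm}

\begin{pf}
For linear $T$ and $a\in A_{K}$ we have $\av U^{*}T(Ua)=a\av U^{*}T(U)$, as one checks for $a\in\Ph_{K}$. So $\theta_{K}(b)=\av U^{*}f(U,b)$ satisfies $\delta\theta_{K}(a,b)=f(a,b)$ for $a\in A_{K}$, and a pointwise weak cluster point of the $\theta_{K}$ proves (i). For (ii), note that $\av U^{*}\delta\theta(U,a)=\theta(a)-[a,g_{K}]$.
\end{pf}

\bn\label{kernels}
Let $m=2^{\ell}$, where $\ell\ge4$ is even. The strictly upper triangular part of an $(m+1)\times(m+1)$ operator matrix $x$ has norm at most $(\ell+1)\|x\|\le 2\ell\|x\|$, by repeated bisection.

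For an integer $n$, put $h(n)=1/n$ if $n\neq0$ and $k(n)=1/n$ if $|n|\ge\sqrt m$; both functions are zero otherwise. Write $h=h^{+}-h^{-}$ and $k=k^{+}-k^{-}$ for the decompositions into positive and negative parts. We identify each of these functions with the $m\times m$ Toeplitz matrix it defines. The partial sums of $\sum\sin(nx)/n$ are uniformly bounded, so $\|h\|,\|k\|\lesssim1$. Summing the harmonic series gives
\begin{equation}\label{sums}
\|h^{\pm}\|,\|k^{\pm}\|\lesssim\ell,\qquad \frac1m\sum_{i,i'=1}^{m}h^{+}(i'-i)\gtrsim\ell,\qquad\frac1m\sum_{i,i'=1}^{m}k^{+}(i'-i)\gtrsim\ell .
\end{equation}

\section{The main theorem and some consequences}

\bn\label{main}
The following is proved in Section 7.

\noindent
\begin{stm}{Theorem}
Let $A$ be the CAR algebra. For every $R>0$ there is a coboundary $f\in\delta C^{2}(A,A)$ with $\|f\|\le1$, all of whose primitives in $C^{2}(A,A)$ have norm at least $R$.
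\end{stm}

\bn
\begin{stm}{Corollary}
The space $\delta C^{2}(A,A)$ is not norm closed, and $H^{3}(A,A)$ is infinite-dimensional.
\end{stm}

\begin{pf}
The first statement follows from the open mapping theorem. For the second, recall that a bounded operator between Banach spaces has closed range as soon as its range has finite codimension.
\end{pf}

\bn
\begin{stm}{Corollary}
There is a separable, simple, unital and nuclear $C^{*}$-algebra which has a bounded $3$-cocycle with values in the algebra that is not the coboundary of any bounded cochain with values in the algebra.
\end{stm}

\bn
{\sc Remarks:} (i) The stability theorem of Johnson (\cite{J2}) and Raeburn and Taylor (\cite{RT}) for perturbations of the product assumes that $H^{2}$ and $H^{3}$ vanish. This hypothesis fails for the CAR algebra. We do not claim that the conclusion fails.

(ii) The theorem concerns bounded cochains in degree three. We make no assertion about other degrees or about completely bounded cohomology.

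\section{The strategy of the proof}

\bn\label{probe}
We shall measure cochains with functionals which almost annihilate any prescribed $A$-valued map.

\noindent
\begin{stm}{Definition}
Let $K<K'$ be integers, let $C>0$, and let $\varkappa:\N\to\N$ satisfy $\varkappa(n)\ge n$. A $(K,K',\varkappa,C)$-probe $Z$ is a finite family of integers $L_{\lambda}\ge K$ with $\varkappa(L_{\lambda})\le K'$, elements $a_{\lambda}\in A_{L_{\lambda}}$ and functionals $\omega_{\lambda}\in A_{K'}^{*}$ such that
\begin{itemize}
\item[(i)] $\omega_{\lambda}$ vanishes on $A_{\varkappa(L_{\lambda})}$,
\item[(ii)] $\sum_{\lambda}\|a_{\lambda}\|\|\omega_{\lambda}\|\le C$,
\item[(iii)] $\sum_{\lambda}a_{\lambda}\otimes\omega_{\lambda}$ has projective tensor norm at most $1$.
\end{itemize}
\end{stm}

For a unit vector $\vartheta\in\Kh^{K'}$, let $\omega_{\lambda}^{\vartheta}=\omega_{\lambda}\otimes\langle\,\cdot\,\vartheta,\vartheta\rangle$, a functional on $\Bh(\Kh)$. For $\theta\in C^{1}(A,\Bh(\Kh))$ put $Z^{\vartheta}(\theta)=\sum_{\lambda}\omega_{\lambda}^{\vartheta}(\theta(a_{\lambda}))$. By (iii), $|Z^{\vartheta}(\theta)|\le\|\theta\|$.

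\bn\label{criterion}
\begin{stm}{Proposition}
Let $\chi\in C^{1}(A,\Bh(\Kh))$ and $\psi\in C^{2}(A,\Bh(\Kh))$. Let $R,C>0$, and let $\Nh\subset\N$ be infinite. Suppose that
\begin{itemize}
\item[a)] $\delta\chi-\psi$ is $A$-valued;
\item[b)] as $K\to\infty$ in $\Nh$,
\[
\dist\Big(\av_{U\in\Ph_{K}}U^{*}\chi(U),A\Big)\to0\quad\text{and}\quad\sup_{q,a}\,\dist(q\chi(a),A)\to0,
\]
where $q$ runs over the minimal projections of $A_{K}$ and $a$ over the unit ball of $A$;
\item[c)] for every $K\in\Nh$ and every $\varkappa$ there are $K'\in\Nh$ and a $(K,K',\varkappa,C)$-probe $Z$ with $\mathrm{Re}\,Z^{\vartheta}(\chi)\ge R$ for all unit vectors $\vartheta\in\Kh^{K'}$.
\end{itemize}
Then $\delta\psi\in\delta C^{2}(A,A)$, and every primitive $\Psi\in C^{2}(A,A)$ of $\delta\psi$ satisfies $\|\psi-\Psi\|\ge R/5$.
\end{stm}

\bn
So we need $\chi$ and $\psi$ with $R$ much larger than $\|\psi\|$. The map $\chi$ will be an infinite matrix whose rows and columns are indexed by the nodes of a tree. Along a branch, the entry in row $\nu$ and column $\mu$ is a combination of terms $\varepsilon_{i}\varphi_{i}$, where the $\varphi_{i}$ are $1$-cochains and the $\varepsilon_{i}$ are signs. The coefficients come from $h^{+}$ and $k^{+}$, and they vanish unless $i<\mu<\nu$. By (\ref{sums}), a suitable probe will give $R\gtrsim\ell^{2}$.

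Modulo $A$-valued maps, one has some freedom to add terms to $\delta\chi$ in which the three indices are ordered differently. Up to a small error, this allows us to replace one of $h^{+}$ and $k^{+}$ by the bounded matrix $h$ or $k$ in each part of $\delta\chi$. It saves a factor $\ell$. However, the $\varphi_{i}$ add up like a paraproduct, which costs a factor $\ell$ again, so that nothing has been gained yet.

To get past this, we repeat the construction many times and arrange that each $\varphi_{i}$ is small on projections of very small trace. A vector on which the paraproduct is large in most repetitions must lie close to the range of such a projection. The average cost then drops to $\ell/\sqrt{\log\ell}$. On the other hand, the probe has to survive, and it halves the trace of its support at each repetition. The two requirements can be met together if the repetitions are grouped into blocks whose lengths grow geometrically, so that each block is longer than all earlier ones combined. We end up with $R/\|\psi\|\gtrsim\sqrt{\log\ell}$.

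\section{Passing to small corners}

In this section we prove Proposition \ref{criterion}. By a), $\psi-\delta\chi$ is an $A$-valued primitive of $\delta\psi$. Let $\Psi\in C^{2}(A,A)$ be any primitive of $\delta\psi$.

\bn
By \ref{averaging}(i) there is $\theta$ with $\delta\theta=\psi-\Psi$ and $\|\theta\|\le\|\psi-\Psi\|$. Then $\delta(\chi-\theta)$ is $A$-valued. Let $g_{K}$ be the operators which \ref{averaging}(ii) associates with $\chi-\theta$. Fix $\varepsilon>0$. After removing finitely many elements from $\Nh$, both quantities in b) are less than $\varepsilon$. In particular, for $K\in\Nh$ there is $g_{K}'\equiv g_{K}$ with $\|g_{K}'\|\le\|\theta\|+\varepsilon$.

For a unit vector $\sigma\in\Kh_{K}$, let $q_{\sigma}\in A_{K}$ be the corresponding minimal projection. Define $\Phi_{\sigma}:\Bh(\Kh)\to1\otimes\Bh(\Kh^{K})$ by $q_{\sigma}bq_{\sigma}=q_{\sigma}\Phi_{\sigma}(b)$. This is a conditional expectation, and it maps $A$ into $A$. For $L\ge K$ put
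\[
d_{K,\sigma}=g_{K}'-\Phi_{\sigma}(g_{K}'),\qquad y_{K,L,\sigma}=4\av_{x}\,(1-x)\Phi_{\sigma}(\theta(q_{\sigma}x))x .
\]
Here $x$ runs over the projections $(1\pm U)/2$, where $U$ is a tensor product of Pauli matrices and identities at the sites $K+1,\ldots,L$.

\bn\label{corner}
\begin{stm}{Lemma}
For $K\in\Nh$, $L\ge K$ and $a\in A_{L}$,
\[
\dist\big(\chi(a)-\theta(a)-[a,d_{K,\sigma}]-[a,y_{K,L,\sigma}],\,A\big)\le8\varepsilon\|a\| .
\]
\end{stm}

\begin{pf}
The operator $g_{L}-g_{K}$ commutes with $A_{K}$ modulo $A$. Averaging over $\Ph_{K}$ shows that it is congruent to an element of $1\otimes\Bh(\Kh^{K})$, hence to its image under $\Phi_{\sigma}$. So $g_{L}\equiv d_{K,\sigma}+y$, where $y=\Phi_{\sigma}(g_{L})$.

With $U$ and $x$ as above, $\av_{U}UyU$ commutes with $A_{L}$, and
\[
y-\av_{U}UyU=4\av_{x}\,(1-x)yx=-4\av_{x}\,(1-x)[x,y]x .
\]
Moreover,
\[
[x,y]=\Phi_{\sigma}([q_{\sigma}x,g_{L}])\equiv\Phi_{\sigma}(q_{\sigma}\chi(q_{\sigma}x))-\Phi_{\sigma}(\theta(q_{\sigma}x)),
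\]
and the first term on the right is within $\varepsilon$ of $A$ by b). Now use $\chi(a)-\theta(a)\equiv[a,g_{L}]$.
\end{pf}

\bn
{\sc Proof of Proposition \ref{criterion}:}
For fixed $L$, the operators in Lemma \ref{corner} with $\|a\|\le1$ form a norm compact set as $K$, $\sigma$ and $a$ vary. Choose $\varkappa(L)\ge L$ such that all of them are within $9\varepsilon$ of $A_{\varkappa(L)}$. Let $Z$ be a probe as in c). By \ref{probe}(i)--(iii), for all $\sigma$ and $\vartheta$ we have
\begin{equation}\label{excess}
R':=R-5\|\theta\|-(4+9C)\varepsilon\le\mathrm{Re}\sum_{\lambda}\omega_{\lambda}^{\vartheta}([a_{\lambda},y_{K,L_{\lambda},\sigma}]).
\end{equation}
It suffices to show that $R'\le0$. Suppose that $R'>0$.

On the matrix algebra of the sites $K+1,\ldots,K'$, the functional $z\mapsto\omega_{\lambda}([a_{\lambda},(1-x)zx])$ has norm at most $2\|a_{\lambda}\|\|\omega_{\lambda}\|$. By the singular value decomposition it is a positive combination, with total weight equal to its norm, of functionals $\langle\,\cdot\,\eta,\xi\rangle$, where $\xi$ and $\eta$ are unit vectors with $x\xi=0$ and $x\eta=\eta$. Hence there are $0<c\le8C$ and a finitely supported random triple $(x,\xi,\eta)$ of this kind such that (\ref{excess}) reads
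\[
R'\le c\,\E\,\mathrm{Re}\,\langle\theta(q_{\sigma}x)(\sigma\otimes\eta\otimes\vartheta),\sigma\otimes\xi\otimes\vartheta\rangle .
\]
Neither $c$ nor the distribution of the triple depends on $\sigma$ or $\vartheta$.

Do this for $N$ consecutive pairs from a sequence $K_{1}<\ldots<K_{N+1}$ in $\Nh$, chosen inductively by c). We obtain constants $c_{n}$ and triples $(x_{n},\xi_{n},\eta_{n})$, which we take to be independent. Fix unit vectors $\xi_{0}\in\Kh_{K_{1}}$ and $\xi_{N+1}\in\Kh^{K_{N+1}}$. Put $\xi=\xi_{0}\otimes\ldots\otimes\xi_{N+1}$, and let $\eta^{(n)}$ be the same vector with $\eta_{n}$ in place of $\xi_{n}$. Let $q_{n}\in A_{K_{n}}$ be the projection onto $\xi_{0}\otimes\ldots\otimes\xi_{n-1}$. Since $x_{n}\xi_{n}=0$, the projections $q_{n}x_{n}$ are pairwise orthogonal and the $\eta^{(n)}$ are orthonormal. With further independent random signs $\epsilon_{n}$ we get
\[
NR'\le\E\,\mathrm{Re}\,\Big\langle\theta\Big(\sum_{n}\epsilon_{n}q_{n}x_{n}\Big)\sum_{n}\epsilon_{n}c_{n}\eta^{(n)},\xi\Big\rangle\le8C\sqrt N\,\|\theta\| .
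\]
This is impossible for large $N$.\hfill$\Box$

\section{Scrambling symmetries}

\bn\label{tree}
{\sc Notation:} Fix $m=2^{\ell}$ as in \ref{kernels}. We consider \emph{steps} $i=1,\ldots,T$, divided into consecutive intervals $I_{1},I_{2},\ldots$ of length $m$, called \emph{runs}. The runs are grouped into $m$ consecutive \emph{blocks}, where block $s$ consists of $N_{s}=2^{s}m$ runs; this determines $T$. If $I_{j}$ lies in block $s$, then $j\le2N_{s}$. Let $i(j)$ be the first step of $I_{j}$, with $i(j+1)=T+1$ for the last run, and let $\nu_{s}$ be the first step of block $s$. Put $G=\prod_{j}\{0,\ldots,m\}$, with one factor for each run.

Take a forest whose nodes have depths $1,\ldots,T+1$. There are countably infinitely many nodes of depth $1$. Each node of depth at most $T$ has countably infinitely many children labelled $+1$, and as many labelled $-1$. We identify the nodes with the positive integers in such a way that children are larger than their parents, and write $u\preceq v$ if $u$ equals $v$ or is an ancestor of $v$.

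Let $d\ge1$ be an integer, to be chosen in Section 7. The \emph{level} $n(u)$ of a node is defined by
\[
n(1)=1,\qquad n(u+1)=2n(u)+4(u+d)+|G| .
\]
Constants denoted by $C_{m}$ may depend on $m$, but not on $d$.

A \emph{branch} is a chain $p=(t_{1}\prec\ldots\prec t_{T+1})$. Given a branch, let $\varepsilon_{i}$ be the label of $t_{i+1}$ and put $M_{i}=A_{n(t_{i})}$. Let $E_{i}$ be the trace preserving conditional expectation onto $M_{i}$, let $e_{i}\in\Bh(H)$ be the corresponding projection, and put $\Delta_{i}=E_{i+1}-E_{i}$. We usually suppress the dependence on $p$.

\bn\label{scramble}
\begin{stm}{Lemma}
There are symmetries $F_{i}\in A_{2n(t_{i})+1}\subset M_{i+1}$, with $F_{i}$ depending only on $t_{i}$, such that
\begin{itemize}
\item[(i)] $E_{i}(F_{i})=0$;
\item[(ii)] the $F_{i}$, $i\in I_{j}$, anticommute, so that $a_{j}=m^{-1/2}\sum_{i\in I_{j}}\varepsilon_{i}F_{i}$ is a symmetry, and they commute with $a_{1},\ldots,a_{j-1}$;
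\item[(iii)] $\|E_{i}(F_{i}yF_{i})\|\le2^{j+m}\tau(y)$ for $i\in I_{j}$ and positive $y\in M_{i}$.
\end{itemize}
\end{stm}

\begin{pf}
Suppose that at the start of run $j$ we have a unital copy $D\subset M_{i(j)}$ of the $2^{j-1}\times 2^{j-1}$ matrices which contains $a_{1},\ldots,a_{j-1}$. During the run we carry along a full matrix algebra $D\subset D_{i}\subset M_{i}$ and a symmetry $W_{i}\in D_{i}\cap D'$. The earlier $F$'s of the run will lie in $D_{i}\cap D'$ and anticommute with $W_{i}$. We start with $D_{i(j)}=D$ and $W_{i(j)}=1$.

Write $n=n(t_{i})$ and $M_{i}=D_{i}\otimes B$. Choose a unital copy of $B$ at the sites $n+1,\ldots,2n$, and let $\Sigma$ be the flip between $B$ and this copy. Let $\mathsf x,\mathsf z$ be anticommuting symmetries at site $2n+1$. Put
\[
F_{i}=W_{i}\Sigma\mathsf x,\qquad W_{i+1}=W_{i}\mathsf z,\qquad D_{i+1}=C^{*}(D_{i},\Sigma\mathsf x,\mathsf z).
\]
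The symmetries $\Sigma\mathsf x$ and $\mathsf z$ anticommute with each other and commute with $D_{i}$. So $D_{i+1}$ is a full matrix algebra of twice the size of $D_{i}$, the inductive hypotheses persist, and (i) and (ii) hold. For $y\in M_{i}$ we have $E_{i}(F_{i}yF_{i})=W_{i}(\id\otimes\tau)(y)W_{i}$. This gives (iii), because $D_{i}$ has size at most $2^{j+m}$.

At the end of the run, $a_{j}$ and $W_{i(j+1)}$ are anticommuting symmetries which commute with $D$. Together with $D$ they generate the matrix algebra of size $2^{j}$ needed for the next run.
\end{pf}

\bn\label{words}
For $g\in G$ let $F_{g}$ be the ordered product whose $j$-th factor is $1$ if $g_{j}=0$, and is the $g_{j}$-th symmetry of run $j$ otherwise. If $g\neq g'$, consider the last run in which they differ, and let $i^{*}$ be the largest step of this run used by $g$ or $g'$. Then $F_{g'}F_{g}^{*}$ is a product in which $F_{i^{*}}$ occurs once and all other factors have smaller indices. Hence
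\begin{equation}\label{orth}
E_{i^{*}}(F_{g'}F_{g}^{*})=0 .
\end{equation}
Let $G_{i}$ be the set of those $g$ for which $g_{j}=0$ whenever $i(j)<i$. By (\ref{orth}), the subspaces $M_{i}F_{g}$, $g\in G_{i}$, of $H$ are pairwise orthogonal. Therefore
\[
J_{i}:H\to L^{2}(M_{i})\otimes\ell^{2}(G),\qquad J_{i}\xi=\sum_{g\in G_{i}}e_{i}(\xi F_{g}^{*})\otimes\delta_{g},
\]
is a partial isometry which is left $M_{i}$-linear. For the same reason,
\[
\iota_{j}(x)=\sum_{g\in G_{i(j+1)}}\rho(F_{g})\,x\,\rho(F_{g})^{*}
\]
defines a $*$-homomorphism from $e_{i(j+1)}\Bh(H)e_{i(j+1)}$ to $\Bh(H)$, and it is a bimodule map over $\pi(M_{i(j+1)})$.

For $i\in I_{j}$ and $a\in A$ we put
\[
\varphi_{i}^{0}(a)=e_{i}\pi(a)\rho(F_{i})e_{i},\qquad\varphi_{i}(a)=\iota_{j}(\varphi_{i}^{0}(a)).
\]
These are self-adjoint contractive $M_{i}$-bimodule maps which vanish on $M_{i}$. Here and below, $\Bh(H)$ is an $A$-bimodule via $\pi$.

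\bn\label{smooth}
\begin{stm}{Lemma}
For $i\in I_{j}$ and $a,y\in A$,
\[
\|\pi(y)\varphi_{i}^{0}(a)\|\le2^{(j+m)/2}\|y\|_{2}\|a\| .
\]
The same bound holds for $\varphi_{i}$ if $y\in M_{i}$, and with an extra factor $|G|$ for all $y\in A$.
\end{stm}

\begin{pf}
Replacing $y$ by $E_{i}(y^{*}y)^{1/2}$ changes neither side, so let $y\in M_{i}$. For $\xi,\eta\in M_{i}$,
\[
|\langle\pi(y)\varphi_{i}^{0}(a)\eta,\xi\rangle|=|\tau(ya\,\eta F_{i}\xi^{*})|\le\|y\|_{2}\|a\|\|\eta F_{i}\xi^{*}\|_{2}.
\]
By \ref{scramble}(iii), $\|\eta F_{i}\xi^{*}\|_{2}^{2}=\tau(\eta^{*}\eta E_{i}(F_{i}\xi^{*}\xi F_{i}))\le2^{j+m}\|\eta\|_{2}^{2}\|\xi\|_{2}^{2}$. The statements about $\varphi_{i}$ hold because $\iota_{j}$ is a contractive module map and $\pi$ commutes with $\rho$.
\end{pf}

\bn
Put
\[
\Pi_{i}(a)=e_{i}\pi(a)(e_{i+1}-e_{i})=e_{i}\pi(\Delta_{i}a),\qquad\Pi_{i}'(a)=\Pi_{i}(a^{*})^{*}=\pi(\Delta_{i}a)e_{i}.
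\]
The range of $\rho(F_{i})e_{i}$ lies under $e_{i+1}-e_{i}$, so
\begin{equation}\label{factor}
\varphi_{i}^{0}(a)=\Pi_{i}(a)\rho(F_{i})e_{i}=e_{i}\rho(F_{i})\Pi_{i}'(a).
\end{equation}
The $\Pi_{i}(a)$ have orthogonal right supports, and their sum over a run is a triangular truncation of a compression of $\pi(a)$. So \ref{kernels} yields
\begin{equation}\label{para}
\Big\|\sum_{i\in I_{j}}\Pi_{i}(a)\Pi_{i}(a)^{*}\Big\|\le4\ell^{2}\|a\|^{2},\qquad\Big\|\sum_{i\in I_{j}}\Pi_{i}(a)^{*}\Pi_{i}(a)\Big\|\le\|a\|^{2}.
\end{equation}

\bn\label{row}
The next lemma improves, on average over a block, the bound which (\ref{para}) gives for the $\varphi_{i}$. The exponential moment argument in its proof follows Ahlswede and Winter (\cite{AW}). It uses the Golden--Thompson inequality $\tau(e^{x+y})\le\tau(e^{x}e^{y})$ for self-adjoint matrices $x,y$ (cf.\ \cite{Bh}, Section IX.3).

\noindent
\begin{stm}{Lemma}
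If $\|a\|\le1$, then
\[
\Big\|\sum_{i\text{ in block }s}\varphi_{i}(a)\varphi_{i}(a)^{*}\Big\|\lesssim N_{s}\,\frac{\ell^{2}}{\log\ell}.
\]
\end{stm}

\begin{pf}
We omit $\pi$ from the notation and write $N=N_{s}$. For a run $I_{j}$ in block $s$ and $b\in A$, let $Y_{j}(b)$ be the row $(\varphi_{i}(b))_{i\in I_{j}}$, and put
\[
S_{j}(b)=\sum_{i\in I_{j}}E_{i}\big((\Delta_{i}b)(\Delta_{i}b)^{*}\big)\in M_{i(j+1)} .
\]
The map $Y_{j}$ is left $M_{i(j)}$-linear. From (\ref{factor}), (\ref{para}) and the orthogonality of martingale differences we get
\begin{equation}\label{three}
\|Y_{j}(b)\|\le2\ell\|b\|,\qquad Y_{j}(b)Y_{j}(b)^{*}\le S_{j}(b),\qquad E_{i(j)}(S_{j}(b))\le\|b\|^{2}.
\end{equation}

Let $t=5N/\log_{2}\ell\ge1$. We define positive elements $P_{j}\in M_{i(j)}$ recursively, starting with $P_{j}=0$ for the first run of the block. Given $P_{j}$, put
\[
z_{j}=1_{[0,t]}(P_{j}),\qquad b_{j}=(1+P_{j}/t)z_{j}a,\qquad p_{j}=1_{(4\ell,\infty)}(S_{j}(b_{j})),
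\]
and $P_{j+1}=P_{j}+p_{j}$. Then $\|b_{j}\|\le2$, so $E_{i(j)}(p_{j})\le1/\ell$ by (\ref{three}). With $R_{j}=(1+P_{j}/t)^{-1}$ we have
\begin{equation}\label{split}
Y_{j}(a)=R_{j}Y_{j}(b_{j})+(1-z_{j})Y_{j}(a).
\end{equation}

Consider the second summand. The Golden--Thompson inequality gives
\[
\tau(\ell^{P_{j+1}})\le\tau\big(\ell^{P_{j}}(1+(\ell-1)p_{j})\big)\le2\tau(\ell^{P_{j}}).
\]
Hence $\tau(1-z_{j})\le2^{N}\ell^{-t}=2^{-4N}$. Since $j\le2N$ and $m\le N$, Lemma \ref{smooth} shows that
\[
\|(1-z_{j})Y_{j}(a)\|^{2}\le m\,2^{j+m}2^{-4N}\le1 .
\]

For the first summand, split $Y_{j}(b_{j})$ along $p_{j}$ and $1-p_{j}$. By (\ref{three}),
\[
Y_{j}(b_{j})Y_{j}(b_{j})^{*}\le8\ell+32\ell^{2}p_{j}.
\]
If $x\ge1$ and $q$ is a projection, then
\[
x^{-1}-(x+q)^{-1}=x^{-1}q(1+qx^{-1}q)^{-1}qx^{-1}\ge\tfrac12x^{-1}qx^{-1}.
\]
Apply this to $x=t+P_{j}$ and $q=p_{j}$ and sum over $j$. The left hand sides telescope, and we obtain $\sum_{j}R_{j}p_{j}R_{j}\le2t$.

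By (\ref{split}), the row $(Y_{j}(a))_{j}$ therefore has norm at most $(8\ell N+64\ell^{2}t)^{1/2}+N^{1/2}$. This proves the lemma.
\end{pf}

\bn\label{cutoff}
We decompose $\delta\varphi_{i}=\gamma_{i}+\Xi_{i}$, where
\[
\gamma_{i}(a,b)=\delta\varphi_{i}(E_{i+1}a,E_{i+1}b).
\]
So $\Xi_{i}(a,b)=0$ if $a,b\in M_{i+1}$. The $\gamma_{i}$ are small in the following sense.

\noindent
\begin{stm}{Lemma}
If $\|a\|,\|b\|\le1$, then the row $\big(\sum_{i\in I_{j}}k^{-}(\mu-i)\varepsilon_{i}\gamma_{i}(a,b)\big)_{\mu\in I_{j}}$ has norm $\lesssim1$.
\end{stm}

\begin{pf}
The cochain $\delta\varphi_{i}$ vanishes if one of its arguments lies in $M_{i}$, so $\gamma_{i}(a,b)=\delta\varphi_{i}(\Delta_{i}a,\Delta_{i}b)$. By (\ref{factor}), this is the image under $\iota_{j}$ of
\[
\Pi_{i}'(a)\rho(F_{i})\Pi_{i}'(b)-\Pi_{i}(a)\rho(F_{i})\Pi_{i}'(b)+\Pi_{i}(a)\rho(F_{i})\Pi_{i}(b).
\]
By (\ref{para}), each of the three terms has the form $x_{i}y_{i}$, where the row $(x_{i})$ and the column $(y_{i})$ have norm at most $2\ell$. For vectors $\eta_{\mu}\in H$, the Cauchy--Schwarz inequality gives
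\[
\Big\|\sum_{i,\mu}k^{-}(\mu-i)\varepsilon_{i}x_{i}y_{i}\eta_{\mu}\Big\|^{2}\le4\ell^{2}\sum_{n}k^{-}(n)^{2}\sum_{i,\mu}\|y_{i}\eta_{\mu}\|^{2}\lesssim\frac{\ell^{4}}{\sqrt m}\sum_{\mu}\|\eta_{\mu}\|^{2}.
\]
Finally, $\ell^{4}\lesssim2^{\ell/2}=\sqrt m$.
\end{pf}

\section{Assembling operators along the tree}

We now turn families of matrices over $\Bh(H)$, indexed by the branches, into single operators on $\Kh$.

\bn\label{positions}
For a node $u$, let $\zeta_{u}\in\Kh$ be the basis vector with $|1\rangle$ at the sites $n(w)+1$, $w\preceq u$, and $|0\rangle$ elsewhere. Let $f_{u}$ be the minimal projection of $A_{n(u+1)}$ which fixes $\zeta_{u}$. Then $f_{v}\le f_{u}$ if $u\preceq v$, and $f_{u}f_{v}=0$ if $u$ and $v$ are incomparable.

Let $r_{u}\in A_{n(u+1)}$ be the projection onto $|1\ldots1\rangle$ at the $4(u+d)$ sites following site $n(u)$. The $r_{u}$ belong to disjoint sets of sites, $r_{u}f_{u}=0$, and $\tau(r_{u})^{1/4}=2^{-u-d}$.

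There remain $n(u)+|G|$ sites of $A_{n(u+1)}$. Take a maximally entangled unit vector between the sites $1,\ldots,n(u)$ and $n(u)$ of the remaining sites. Tensor it with $|1\ldots1\rangle$ at the sites of $r_{u}$, and with one of $|G|$ orthonormal vectors at the last $|G|$ sites. This gives partial isometries $\beta_{u,g}\in r_{u}A_{n(u+1)}f_{u}$, $g\in G$, of rank one in $A_{n(u+1)}$, such that
\[
\beta_{u,g}^{*}\,y\,\beta_{u,g'}=\delta_{g,g'}\tau(y)f_{u}\qquad(y\in A_{n(u)}).
\]
Put $H_{u}=L^{2}(A_{n(u)})\otimes\ell^{2}(G)$ and define
\[
\alpha_{u}:H_{u}\otimes\Kh\to\Kh,\qquad\alpha_{u}(\xi\otimes\delta_{g}\otimes\zeta)=\xi\beta_{u,g}\zeta .
\]
This is a partial isometry with initial projection $1\otimes f_{u}$ and range under $r_{u}$. It is a finite row over $A_{n(u+1)}$, and it intertwines the left action of $A_{n(u)}$ on $H_{u}$ with its action on $\Kh$.

\bn
\begin{stm}{Definition}
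A field is a family $X=(X^{p})$ of $T\times T$ matrices over $\Bh(H)$, indexed by the branches. Put $\|X\|=\sup_{p}\|X^{p}\|$, and let $\tn{X}$ be the least constant such that
\[
\|\pi(y)X^{p}\|,\ \|X^{p}\pi(y)\|\le\tn{X}\,\|y\|_{2}
\]
for all $p$ and all $y\in A$. We call $X$ admissible if $\tn{X}<\infty$ and if the following holds: for all $\nu,\mu$ and every node $w$ of depth $\max(\nu,\mu)$ there is $N$ such that, on the branches through $w$, the operator $J_{\nu}X^{p}_{\nu\mu}J_{\mu}^{*}$ depends only on $p\cap\{1,\ldots,N\}$.
\end{stm}

Let $1_{w}$ be the indicator function of the set of branches through $w$. These functions are linearly independent, since each node of depth at most $T$ has infinitely many children. They multiply like the $f_{w}$. So $1_{w}\mapsto f_{w}$ defines a $*$-homomorphism on their span, which is an increasing union of finite-dimensional $C^{*}$-algebras.

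Let $X$ be admissible and let $u,v$ be nodes of depths $\nu,\mu\le T$. Consider the function which equals $J_{\nu}X_{\nu\mu}^{p}J_{\mu}^{*}$ on branches through both $u$ and $v$, and vanishes elsewhere. It is a finite sum $\sum_{w}x_{w}1_{w}$ with $x_{w}\in\Bh(H_{v},H_{u})$. Put $\tilde X_{uv}=\sum_{w}x_{w}\otimes f_{w}$. As $*$-homomorphisms are completely contractive, $\tilde X=(\tilde X_{uv})$ is an operator on $\bigoplus_{u}H_{u}\otimes\Kh$ of norm at most $\|X\|$. Each $\alpha_{u}\tilde X_{uv}\alpha_{v}^{*}$ lies in $A$.

\bn\label{assemble}
\begin{stm}{Lemma}
For an admissible field $X$, the sums $\sum_{u,v\le N}\alpha_{u}\tilde X_{uv}\alpha_{v}^{*}$ converge weakly to an operator $\Theta(X)$, and
\[
\|\Theta(X)\|\le\|X\|+2^{2-d}\tn{X}.
\]
If $X_{n}$ are admissible, $\|X_{n}\|\to0$ and $\sup_{n}\tn{X_{n}}<\infty$, then $\|\Theta(X_{n})\|\to0$.
\end{stm}

\begin{pf}
For a finite set $S$ of nodes put $r_{S}=\prod_{w\in S}r_{w}$. Let $V_{S}$ be the row whose $u$-th entry is
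\[
r_{S}\prod_{w<u,\,w\notin S}(1-r_{w})\,\alpha_{u}
\]
if $u>\max S$, and zero otherwise; here $\max\emptyset=0$. For $\max S<u<u'$, the entry at $u$ has range under $r_{u}$ and the entry at $u'$ has range under $1-r_{u}$. So $V_{S}$ is a contraction. The $u$-th entries of all the $V_{S}$ add up to $\alpha_{u}$.

For $u>\max S$ we have $r_{S}\in A_{n(u)}$, so $r_{S}$ can be moved through $\alpha_{u}$ and the corresponding $J_{\nu}$. Hence
\[
\|V_{S}\tilde XV_{S'}^{*}\|\le\sup_{p}\|\pi(r_{S})X^{p}\pi(r_{S'})\|\le\min\big\{\|X\|,\ \tn{X}\,\tau(r_{S})^{1/4}\tau(r_{S'})^{1/4}\big\}.
\]
The same bound holds if $\tilde X$ is truncated to $u,v\le N$. Now
\[
\sum_{S}\tau(r_{S})^{1/4}=\prod_{u}(1+2^{-u-d})\le\exp(2^{-d}).
\]
By dominated convergence, $\Theta(X)$ exists and equals $\sum_{S,S'}V_{S}\tilde XV_{S'}^{*}$, and the last assertion of the lemma holds. Separating the term $S=S'=\emptyset$, we get
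\begin{equation}\label{leading}
\|\Theta(X)-V_{\emptyset}\tilde XV_{\emptyset}^{*}\|\le2^{2-d}\tn{X},
\end{equation}
which gives the norm estimate.
\end{pf}

\bn\label{vectors}
Fix a branch $p$ and a unit vector $\zeta\in f_{t_{T+1}}\Kh$. For $\xi\in A$ and $\nu\le T$ put
\[
\xi^{[\nu]}=\alpha_{t_{\nu}}(J_{\nu}\xi\otimes\zeta)\in\Kh .
\]
This vector has the same norm as $J_{\nu}\xi$.

\noindent
\begin{stm}{Lemma}
Let $\xi,\eta\in A$.
\begin{itemize}
\item[(i)] If $\nu\neq\mu$, then $\langle y\eta^{[\mu]},\xi^{[\nu]}\rangle=0$ for all $y\in M_{\max(\nu,\mu)}$.
\item[(ii)] If $J_{\nu}^{*}J_{\nu}\xi=\xi$ and $J_{\mu}^{*}J_{\mu}\eta=\eta$, then for every admissible $X$,
\[
|\langle\Theta(X)\eta^{[\mu]},\xi^{[\nu]}\rangle-\langle X_{\nu\mu}^{p}\eta,\xi\rangle|\lesssim2^{-d}\tn{X}\,\|\xi\|\|\eta\|,
\]
where $\|\xi\|$ and $\|\eta\|$ are the norms in $A$.
\end{itemize}
\end{stm}

\begin{pf}
Write $u=t_{\nu}$.

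(i) By symmetry, let $\nu>\mu$. Then $y\eta^{[\mu]}\in M_{\nu}\zeta$. The projection $r_{u}$ commutes with $M_{\nu}$, annihilates $\zeta$ and fixes $\xi^{[\nu]}$.

(ii) Put $r=1-\prod_{w<u}(1-r_{w})\in M_{\nu}$, so that $\|r\xi\|_{2}\le2^{-d}\|\xi\|$. The contraction $V_{\emptyset}$ maps the vector $J_{\nu}((1-r)\xi)\otimes\zeta$ in the $u$-th summand to $((1-r)\xi)^{[\nu]}$, which has the same norm. So $V_{\emptyset}^{*}$ maps the latter vector back to the former. It follows that $V_{\emptyset}^{*}\xi^{[\nu]}$ is within $2^{1-d}\|\xi\|$ of the vector $J_{\nu}\xi\otimes\zeta$ in the $u$-th summand. The same applies to $\eta$. Since $f_{w}\zeta=1_{w}(p)\zeta$ for all $w$, the claim follows from (\ref{leading}).
\end{pf}

\section{The proof of Theorem \ref{main}}

We construct $\chi$ and $\psi$ and verify the hypotheses of Proposition \ref{criterion}, with $\Nh=\{n(u)\mid u\ge1\}$.

\bn
Let $h'$ and $k'$ be among the kernels of \ref{kernels}, and let $c=(c_{i})$ be one of the families $\varphi$, $\delta\varphi$, $\gamma$, $\Xi$. We define a field-valued cochain $[h',k',c]$ as follows. If $\mu$ lies in a run $I_{j}$ of block $s$, then the entry in position $(\nu_{s'},\mu)$ is
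\[
N_{s}^{-1/2}\,h'(s'-s)\sum_{i\in I_{j}}k'(\mu-i)\,\varepsilon_{i}c_{i}.
\]
All other rows are zero. This matrix is the product of $h'$ with a direct sum of rows, one for each block. So Lemmas \ref{row} and \ref{cutoff} give
\begin{equation}\label{brackets}
\|[h',k',\varphi]\|\lesssim\|h'\|\|k'\|\frac{\ell}{\sqrt{\log\ell}},\qquad\|[h',k^{-},\gamma]\|\lesssim\|h'\|.
\end{equation}
The first bound also holds for $[h',k',\delta\varphi]=\delta[h',k',\varphi]$. Put
\begin{gather*}
X=[h^{+},k^{+},\varphi],\qquad X'=[h,k^{+},\varphi],\qquad X''=[h^{-},k^{+},\varphi],\\
Y'=[h^{+},k,\delta\varphi]+[h^{+},k^{-},\gamma]+[h,k^{-},\Xi],\qquad Y''=[h^{-},k^{-},\Xi].
\end{gather*}
Since $h^{+}=h+h^{-}$ and $k^{+}=k+k^{-}$, we have
\begin{equation}\label{decomp}
X=X'+X'',\qquad\delta X=Y'+Y''.
\end{equation}
From (\ref{brackets}), \ref{kernels} and $\Xi=\delta\varphi-\gamma$ we obtain
\begin{equation}\label{small}
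\|X'\|,\ \|Y'\|\lesssim\frac{\ell^{2}}{\sqrt{\log\ell}}.
\end{equation}

\bn\label{admissible}
\begin{stm}{Lemma}
Evaluate any of these five cochains at contractions in $A_{\infty}$, and multiply the result on both sides by contractions in $\pi(A_{\infty})$. The field so obtained is admissible, with $\tn{\,\cdot\,}\le C_{m}$.
\end{stm}

\begin{pf}
Suppose that all the contractions lie in $A_{L}$. Each entry is a linear combination of terms $\varepsilon_{i}\pi(y)\varphi_{i}(z)\pi(y')$ with contractions $y,z,y'\in A_{L}$, and the absolute values of the coefficients add up to at most $C_{m}$. The bound on $\tn{\,\cdot\,}$ follows from Lemma \ref{smooth} and its adjoint version.

Fix $\nu,\mu$ and a node $w$ of depth $\max(\nu,\mu)$, and enlarge $L$ so that $L>n(w)$. Consider branches through $w$ which all have the same nodes of level less than $L$. We claim that the compressed $(\nu,\mu)$ entry is the same for all of them.

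Write $[h,k^{-},\Xi]=[h^{+},k^{-},\Xi]-Y''$. In the presence of $h^{+}$ or $k^{+}$, only steps $i<\max(\nu,\mu)$ contribute. In $Y''$, only steps with $n(t_{i+1})<L$ contribute, since $\Xi_{i}$ vanishes on $M_{i+1}\times M_{i+1}$. In both cases $t_{i+1}$ is common to our branches. So are $\varepsilon_{i}$, $y$, $y'$ and $\varphi_{i}^{0}(z)$.

The matrix coefficients of $J_{\nu}\pi(y)\varphi_{i}(z)\pi(y')J_{\mu}^{*}$ have the form
\[
\sum_{g}\big\langle\varphi_{i}^{0}(z)E_{i}(y'\eta F_{g''}F_{g}^{*}),\,E_{i}(y^{*}\xi F_{g'}F_{g}^{*})\big\rangle
\]
with $\xi\in M_{\nu}$ and $\eta\in M_{\mu}$. They are therefore determined by the conditional expectations onto $A_{L}$ of the words $F_{g'}F_{g}^{*}$. Let $g\neq g'$, and let $i^{*}$ be as in \ref{words}. If $n(t_{i^{*}})\ge L$, the expectation is zero by (\ref{orth}). Otherwise the word itself is common to our branches. This proves the claim.
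\end{pf}

\bn
For $a,b\in A_{\infty}$ put
\[
\chi(a)=\Theta(X(a)),\qquad\psi(a,b)=\Theta(Y'(a,b))+\Theta(X'(a))b-\Theta(X'(a)\pi(b)).
\]
By Lemmas \ref{assemble} and \ref{admissible}, these maps extend to bounded cochains on $A$. If $d$ is large enough in terms of $m$, then (\ref{small}) yields
\begin{equation}\label{psi}
\|\psi\|\lesssim\frac{\ell^{2}}{\sqrt{\log\ell}}.
\end{equation}

\bn
We check \ref{criterion}a). Let $a,b\in A_{L}$. By (\ref{decomp}),
\begin{align*}
(\delta\chi-\psi)(a,b)={}&\Theta(Y''(a,b))+\big(a\Theta(X(b))-\Theta(\pi(a)X(b))\big)\\
&+\big(\Theta(X''(a))b-\Theta(X''(a)\pi(b))\big).
\end{align*}
In each of the three terms only finitely many pairs $(u,v)$ of nodes contribute. In the first, $u\prec v\prec t_{i+1}$ for a node $t_{i+1}$ of level less than $L$. In the second, the rows $u$ with $n(u)\ge L$ cancel, because $\alpha_{u}$ and $J_{\nu}$ are then $A_{L}$-linear; and $X$ is supported on $v\prec u$. In the third, the columns $v$ with $n(v)\ge L$ cancel, and $X''$ is supported on $u\prec v$. So all three terms lie in $A$, and a) follows by continuity.

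\bn
We check \ref{criterion}b). We have just seen that $a\chi(b)\equiv\Theta(\pi(a)X(b))$ for $a,b\in A_{\infty}$. If $q\in A_{K}$ is a minimal projection and $b\in A_\infty$ is a contraction, then $\|\pi(q)X(b)\|\le C_{m}2^{-K/2}$ and $\tn{\pi(q)X(b)}\le C_{m}$. The second limit in b) now follows from Lemma \ref{assemble}.

For the first limit it suffices, by the same lemma, to show that $\av_{U\in\Ph_{K}}\pi(U)^{*}\varphi_{i}^{0}(U)$ tends to zero uniformly over all branches. Let $K=n(w)$. The average equals $c\,\rho(F_{i})e_{i}$, where $c=\av_{U}\pi(U)^{*}e_{i}\pi(U)$. If $w\le t_{i}$, then $c=e_{i}$ and the average is zero. If $w>t_{i}$, then $c$ is $4^{n(t_{i})-K}$ times the projection onto $L^{2}(A_{K})$. So $\|c\|\le4^{n(w-1)-n(w)}$, and this tends to zero.

\bn\label{construct}
It remains to check \ref{criterion}c). Let $K$ and $\varkappa$ be given. Choose a node of depth $1$ and level at least $K$. Inductively, for each chosen node $u$ of depth at most $T$, choose two children with opposite labels and with levels at least $\varkappa(n(u+1))$. Let $K'\in\Nh$ exceed $n(u+1)$ for all chosen nodes $u$.

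Take independent random signs $\varepsilon_{1},\ldots,\varepsilon_{T}$. They determine a random branch through the chosen nodes. Given a unit vector $\vartheta\in\Kh^{K'}$, let $\zeta$ agree with $\zeta_{t_{T+1}}$ at the first $K'$ sites and with $\vartheta$ at the others. We use this $\zeta$ in \ref{vectors}.

Take further independent random signs $\sigma_{j}$, one for each run. By \ref{scramble}(ii), the projections $q_{j}=(1+\sigma_{j}a_{j})/2$ commute. Put $b_{j}=\sqrt2\,q_{j}$, write $b_{<j}$ and $b_{>j}$ for the products over earlier and later runs, and set
\[
\xi=b_{<j}b_{j}b_{>j},\qquad\eta_{j}=b_{<j}b_{>j},\qquad Q_{j}=q_{1}\cdots q_{j-1},\qquad x_{j}=Q_{j}(1-q_{j}).
\]
The $x_{j}$ are pairwise orthogonal projections. Each $b_{j}$ is a combination of $1$ and the $F_{i}$, $i\in I_{j}$, whose coefficients form a unit vector. By \ref{words}, $\xi$ and $\eta_{j}$ are therefore unit vectors in $H$. Moreover, $\xi$ lies in the initial space of every $J_{\nu_{s}}$, and $\eta_{j}$ lies in that of $J_{\mu}$ for $\mu\in I_{j}$. Define
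\begin{equation}\label{Z}
Z^{\vartheta}(\theta)=-\,\E\sum_{s',s=1}^{m}\ \sum_{j\text{ in block }s}\ \sum_{\mu\in I_{j}}m^{-3/2}N_{s}^{-1/2}\,\sigma_{j}\big\langle\theta(x_{j})\eta_{j}^{[\mu]},\xi^{[\nu_{s'}]}\big\rangle .
\end{equation}
All vectors here have the form $y\zeta$ with $y\in A_{K'}$ independent of $\vartheta$. So the functionals have the form $\omega^{\vartheta}$ with $\omega\in A_{K'}^{*}$.

\bn
\begin{stm}{Lemma}
The expression {\rm(\ref{Z})} comes from a $(K,K',\varkappa,C_{m})$-probe.
\end{stm}

\begin{pf}
With yet more independent random signs $\epsilon_{j}$, the expression (\ref{Z}) equals
\[
-\,\E\,\Big\langle\theta\Big(\sum_{j}\epsilon_{j}x_{j}\Big)\sum_{s,j,\mu}\frac{\epsilon_{j}\sigma_{j}}{m\sqrt{N_{s}}}\,\eta_{j}^{[\mu]},\ \frac1{\sqrt m}\sum_{s'}\xi^{[\nu_{s'}]}\Big\rangle .
\]
The argument of $\theta$ is a contraction, and both vectors have norm one by \ref{vectors}(i). This gives \ref{probe}(iii).

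We now regroup the terms. Fix $j$, $\mu\in I_{j}$ and $\nu=\nu_{s'}$. The average of $-\sigma_{j}\langle\theta(x_{j})\eta_{j}^{[\mu]},\xi^{[\nu]}\rangle$ over $\sigma_{j}$ is
\[
\frac1{2\sqrt{2m}}\sum_{i\in I_{j}}\varepsilon_{i}\Big(\big\langle\theta(Q_{j}F_{i})\eta_{j}^{[\mu]},\eta_{j}^{[\nu]}\big\rangle-\big\langle\theta(Q_{j})\eta_{j}^{[\mu]},(b_{<j}F_{i}b_{>j})^{[\nu]}\big\rangle\Big).
\]
Fix $i$, one of the two summands, and values of $\varepsilon_{1},\ldots,\varepsilon_{i-1}$ and $\sigma_{1},\ldots,\sigma_{j-1}$. These data, together with $\mu$ and $\nu$, form an index $\lambda$. They determine $t_{i}$ and the argument $a_{\lambda}\in\{Q_{j}F_{i},Q_{j}\}$, which lies in $A_{L}$ for $L=L_{\lambda}=n(t_{i}+1)$. Let $\omega_{\lambda}$ be the corresponding functional, including the factor $\varepsilon_{i}$, averaged over the remaining signs and multiplied by its weight in (\ref{Z}). Then \ref{probe}(ii) holds with a constant $C_{m}$, and $K\le L\le\varkappa(L)\le n(t_{i+1})\le K'$.

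For \ref{probe}(i), suppose first that $\max(\nu,\mu)>i$. Then $\nu\neq\mu$, since $\nu$ is the first step of a run and $\mu$ lies in the same run as $i$. By \ref{vectors}(i), each functional in the average vanishes on $M_{i+1}\supset A_{\varkappa(L)}$.

Now suppose that $\nu,\mu\le i$. Then $J_{\mu}\eta_{j}$ is $b_{<j}$ tensored with the coefficient vector of $b_{>j}$ in $\ell^{2}(G)$. It does not depend on $\varepsilon_{i}$, although the later symmetries do. In the same way, $J_{\nu}\eta_{j}$ and $J_{\nu}(b_{<j}F_{i}b_{>j})$ do not depend on $\varepsilon_{i}$. So our two vectors have the form $y\zeta$ and $y'\zeta$, where $y,y'\in A_{L}$ do not depend on $\varepsilon_{i}$. The state which $\zeta$ defines on $A_{\varkappa(L)}$ is determined by $t_{i}$. Hence, on $A_{\varkappa(L)}$, the functional is $\varepsilon_{i}$ times a functional which does not depend on $\varepsilon_{i}$. Its average is zero.
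\end{pf}

\bn
Finally, we evaluate the probe at $\chi$. Let $i\in I_{j}$. We have $\varphi_{i}(1)=0$ and $\varphi_{i}(F_{i'})=0$ for $i'<i$, because $\varphi_{i}$ vanishes on $M_{i}$. By \ref{scramble}(i), $\varphi_{i}(F_{i'})=0$ also for $i'>i$. So
\[
\varphi_{i}(x_{j})=-\frac{\sigma_{j}\varepsilon_{i}}{2\sqrt m}\,\pi(Q_{j})\varphi_{i}(F_{i}).
\]
Next, $Q_{j}\xi=\xi$, and $\varphi_{i}^{0}(F_{i})b_{<j}=E_{i}(F_{i}b_{<j}F_{i})=b_{<j}$ by \ref{scramble}(ii). By the definition of $\iota_{j}$,
\[
\langle\pi(Q_{j})\varphi_{i}(F_{i})\eta_{j},\xi\rangle=\langle\varphi_{i}^{0}(F_{i})b_{<j},\,b_{<j}b_{j}\rangle=\frac1{\sqrt2}.
\]
Insert this into (\ref{Z}) and use \ref{vectors}(ii) and Lemma \ref{admissible}. For every $\vartheta$ we find
\[
\Big|Z^{\vartheta}(\chi)-\frac1{2\sqrt2}\Big(\frac1m\sum_{s,s'=1}^{m}h^{+}(s'-s)\Big)\Big(\frac1m\sum_{i,\mu=1}^{m}k^{+}(\mu-i)\Big)\Big|\le C_{m}2^{-d}.
\]
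By (\ref{sums}), if $d$ is large enough in terms of $m$, then \ref{criterion}c) holds with $R=c\,\ell^{2}$ for an absolute constant $c>0$.

Proposition \ref{criterion} now shows that $\delta\psi$ lies in $\delta C^{2}(A,A)$, and that each of its primitives in $C^{2}(A,A)$ has norm at least $c\,\ell^{2}/5-\|\psi\|$. By (\ref{psi}), this is at least $c\,\ell^{2}/10$ for large $\ell$, whereas
\[
\|\delta\psi\|\le4\|\psi\|\lesssim\frac{\ell^{2}}{\sqrt{\log\ell}}.
\]
Rescaling $\delta\psi$ and letting $\ell$ tend to infinity proves Theorem \ref{main}.\hfill$\Box$

\end{document}
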